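\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
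\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}

\begin{document}
\title{Eisenstein classes and $p$-adic exterior square $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Evaluated on tori, the Eisenstein classes of Nori and of Beilinson, Kings and Levin give the Stickelberger elements of totally real fields. We pair them instead with the cuspidal cohomology of $\GL_n$. This produces Stickelberger elements with bounded denominators, hence a $p$-adic $L$-function, for the exterior square of a $p$-ordinary cuspidal representation of weight zero of $\GL_n$ over a totally real field. No self-duality is assumed. For odd $n$ there is no further hypothesis; for even $n$ we need one nonzero twisted central value.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to construct $p$-adic $L$-functions for the exterior square of cuspidal representations of $\GL_n$. Our tool is the family of Eisenstein classes of Nori \cite{nori}, in the integral form due to Beilinson, Kings and Levin \cite{bkl}. Restricted to the units of a totally real field $F$, these classes compute partial zeta values. Galanakis and Spie{\ss} \cite{gs} made them adelic and derived from this new divisibility properties of Stickelberger elements. In such applications the classes are evaluated on a torus, and the $L$-functions that appear are abelian. Here we restrict them to $\GL_{\lceil n/2\rceil}$ over $F$ and multiply by a cuspidal class of $\GL_n$. The resulting Stickelberger elements belong to an $L$-function of degree $n(n-1)/2$.

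We now describe the result. Let $n\ge 3$ and put $m=\lceil n/2\rceil$, $m'=\lfloor n/2\rfloor$. Let $\pi$ be a cuspidal automorphic representation of $\GL_n(\bA_F)$ of \emph{weight zero}, i.e.\ its archimedean components have the infinitesimal character of the trivial representation. Fix a prime $p$ and a valuation ring $R$ of $\overline\bQ\subseteq\bC$ above $p$. We say that $\pi$ is \emph{ordinary} if for every $v\mid p$ there are characters $\alpha_{v,1},\ldots,\alpha_{v,n}:F_v^*\to R^*$ such that $\pi_v$ is a quotient of the unnormalized induction of $\alpha_{v,1}\otimes\cdots\otimes\alpha_{v,n}$ from the lower triangular Borel subgroup. We then put
\[
\beta_{v,i}=\alpha_{v,i}\,|\cdot|_v^{(n+1)/2-i}.
\]
If $\pi_v$ is unramified, these characters give its Satake parameters.

Let $\Sigma$ be a nonempty finite set of finite places not above $p$ that contains all such places where $\pi$ is ramified. Put $S=\Sigma\cup\{v\mid p\infty\}$. For Hecke characters $\chi,\eta$ of finite order, unramified outside $S$, we modify the partial $L$-functions by Tate's gamma factors at $p$:
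\begin{align*}
L^*(s,\pi\otimes\chi)&=L^S(s,\pi\otimes\chi)\prod_{v\mid p}\ \prod_{i\le m}\gamma(s,\beta_{v,i}\chi_v,\psi_v)^{-1},\\
L^*(s,\Lambda^2\pi\otimes\eta)&=L^S(s,\Lambda^2\pi\otimes\eta)\prod_{v\mid p}\ \prod_{\substack{i<j\\ i+j\le n+1}}\gamma(s,\beta_{v,i}\beta_{v,j}\eta_v,\psi_v)^{-1}.
\end{align*}
This is the modification prescribed by Coates and Perrin-Riou \cite{cpr}. We call $\eta$ \emph{critical} if $\eta_v(-1)=(-1)^{n+1}$ for all $v\mid\infty$; this says that $s=1$ is a critical point of the second $L$-function. For even $n$ we need the following hypothesis.
\medskip

\noindent(NV) There is a character $\chi$ as above with $L^S(\frac12,\pi\otimes\chi)\ne0$ and $\alpha_{v,m}\chi_v\ne1$ for all $v\mid p$.
\medskip

Let $\fm$ be an ideal whose prime factors lie in $\Sigma$, and let $\cG$ be the Galois group over $F$ of the union $F^{\fm p^\infty}$ of the narrow ray class fields modulo $\fm p^r$. We will see that $L^*(s,\Lambda^2\pi\otimes\eta)$ is holomorphic at $s=1$ for critical $\eta$. For a finite extension $K/F$ inside $F^{\fm p^\infty}$ we can therefore define the Stickelberger element $\Theta(\pi,K/F)\in\bC[\Gal(K/F)]$ by
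\[
\eta(\Theta(\pi,K/F))=\begin{cases}L^*(1,\Lambda^2\pi\otimes\eta)&\text{if $\eta$ is critical,}\\0&\text{otherwise.}\end{cases}
\]
Our main result is

\begin{theorem}\label{thm:main}
Let $\pi$ be an ordinary cuspidal representation of $\GL_n(\bA_F)$ of weight zero. If $n$ is even, assume {\rm(NV)}. Then there is a period $\Omega\in\bC^*$ such that
\[
\Omega^{-1}\,\Theta(\pi,K/F)\in R[\Gal(K/F)]
\]
for every finite extension $K/F$ inside $F^{\fm p^\infty}$. Hence there is an $R$-valued measure $\mu_\pi$ on $\cG$ with
\[
\int_\cG\eta\,d\mu_\pi=\Omega^{-1}L^*(1,\Lambda^2\pi\otimes\eta)
\]
for every critical character $\eta$ of $\cG$ of finite order.
\end{theorem}

For all $n$, and without (NV), we obtain a measure in two variables for the product of the two $L$-functions (Theorem \ref{thm:twovar}).

\begin{remarks}\label{rem:intro}
(a) Since the $\alpha_{v,i}$ are unit valued and $|\cdot|_v$ is not, the factors at $p$ in $L^*(s,\Lambda^2\pi\otimes\eta)$ have no pole at $s=1$. One of them vanishes exactly when $\alpha_{v,i}\alpha_{v,n+1-i}\eta_v=1$ for some $v$ and $i\le m'$. As $L^S(1,\Lambda^2\pi\otimes\eta)\neq0$ by \cite{shahidi}, the measure $\mu_\pi$ is nonzero. The removal of the Euler factors in $\Sigma$ plays the role of the $T$-smoothing in \cite{gs}.
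\medskip

\noindent(b) For $n=3$ the exterior square is a twist of the contragredient, and for $F=\bQ$ its $p$-adic $L$-function is due to Loeffler and Williams \cite{lw}, after Mahnkopf \cite{mahnkopf}. They use Eisenstein classes for $\GL_2$, and our construction generalizes theirs. For $n\ge4$ we know of no construction in the literature for general $\pi$. For $\pi$ of symplectic type, the cycles we use occur without an Eisenstein class in \cite{ag,djr}, and rationality results are proved in \cite{grobner}. Eisenstein--Kronecker classes are applied to Rankin--Selberg $L$-functions in \cite{ek}.
\medskip

\noindent(c) Hypothesis (NV) is of the kind made in \cite{ag} and is expected to hold always. For $n=4$, $F=\bQ$ and $\pi_p$ unramified it holds for suitable $\Sigma$ by \cite{ry}; here $|\alpha_{p,2}(p)|>1$ because $\pi_p$ is unitary and generic.
\medskip

\noindent(d) We do not treat nonzero weights, and we do not compare $\Omega$ with a motivic period. Nor do we prove the analogue of the divisibility theorem of \cite{gs}, which would bound from below the order of the trivial zeros in (a).
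\end{remarks}

Let us explain the proof. Let $H\cong\GL_m\times\GL_{m'}$ be the subgroup of $\GL_n$ occurring in the integral of Bump and Friedberg \cite{bf}, and let $d=[F:\bQ]$. Its locally symmetric space has dimension $dmm'+(dm-1)$. The first summand is the lowest degree in which $\pi$ has cohomology. The second is the degree of the Eisenstein class of a lattice in $F^m$. So the Bump--Friedberg integral is a cup product of two integral classes, and it remains to evaluate its local factors. At $p$ this is done in section \ref{sec:padic}. The main difficulty is to show that the factors at the real places are not zero. In section \ref{sec:real} we do this without any formula for Whittaker functions: repeated use of Stokes' theorem turns the integral into a single coefficient of an asymptotic expansion. Sections \ref{sec:eis} and \ref{sec:global} contain the global argument.

\paragraph{Notation}
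We write $\bA=\bA_F$ and fix the character $\psi$ of $\bA/F$ with $\psi_v(x)=e^{2\pi ix}$ for $v\mid\infty$. In $G_k=\GL_k$ we denote by $\overline B_k$ the lower Borel subgroup and by $N_k$ the upper unipotent subgroup, on which $\psi$ defines the usual generic character. We embed $G_k$ in the upper left corner of $G_{k+1}$. Let $H_k$ be the centralizer of $\theta_k=\diag((-1)^{k-1},\ldots,-1,1)$. For $h\in H_k$ let $\det_j h$ be the determinant of the block of $h$ with indices $\equiv j\bmod 2$. Let $V_k$ and $V_k^*$ be the spaces of column and row vectors fixed by $\theta_k$. They have dimension $\lceil k/2\rceil$, and $e_k=(0,\ldots,0,1)\in V_k^*$. The Fourier transform of $\phi\in\cS(V_k)$ is $\hat\phi(y)=\int\phi(x)\psi(-yx)\,dx$. For $k=n$ we drop the index from $G_k,H_k,N_k,\overline B_k,V_k$.

Put $s_0=\frac12$ for even $n$ and $s_0=1$ for odd $n$. To $\chi,\eta$ and $s_1,s_2\in\bC$ we attach the character
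\[
\xi(h)=\big(\chi|\cdot|^{s_1+s_0-1}\big)({\det}_1h/{\det}_0h)\cdot\big(\eta|\cdot|^{s_2}\big)({\det}_0h)
\]
of $H$. At $(s_1,s_2)=(s_0,1)$ it is $|\det_n|$ times a character of finite order. The local Bump--Friedberg integral of a Whittaker function $W$ and $\Phi\in\cS(V^*)$ is
\[
Z(W,\Phi,\xi)=\int_{(N\cap H)\backslash H}W(h)\,\Phi(e_nh)\,\xi(h)\,dh .
\]

\section{Bump--Friedberg integrals at the finite places}\label{sec:padic}

In this section $v$ is a finite place, and all groups and vector spaces are taken over $F_v$. We write $A\doteq B$ if $A=c\,\xi(h_0)B$ with $c\in\bC^*$ and $h_0\in H$ independent of $\xi$ and of the test functions involved. Integrals are defined when $\mathrm{Re}(s_1)$ and $\mathrm{Re}(s_2-s_1)$ are large, and elsewhere by meromorphic continuation (see \cite{matringe1}).

\paragraph{The open orbit}
Choose $u_k\in G_k$ such that $u_k\theta_ku_k^{-1}$ is the antidiagonal permutation matrix. Thus its rows $b_i$ satisfy $b_i\theta_k=b_{k+1-i}$. The vectors $b_i+b_{k+1-i}$, $i\le\lceil k/2\rceil$, form a basis of $V_k^*$. Let $y_k$ be their sum, and let $x_k\in V_k$ be the sum of the dual basis.

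\begin{lemma}\label{lem:orbit}
The $H_k$-orbit of $\overline B_ku_k$ is open and dense in $\overline B_k\backslash G_k$, with stabilizer
\[
T_k=\{u_k^{-1}\diag(t_1,t_2,\ldots,t_2,t_1)\,u_k\}.
\]
The maps $h\mapsto(\overline B_ku_kh,\,y_kh)$ and $h\mapsto(\overline B_ku_kh,\,h^{-1}x_k)$ are homeomorphisms of $H_k$ onto dense open subsets of $\overline B_k\backslash G_k\times V_k^*$ and $\overline B_k\backslash G_k\times V_k$.
\end{lemma}

\begin{proof}
View $\overline B_k\backslash G_k$ as the variety of flags $\cF$ of row vectors. The flags opposite to their image under $\theta_k$ form a nonempty Zariski open set. For such a flag the lines $\cF_i\cap\cF_{k+1-i}\theta_k$ are independent, and $\theta_k$ reverses their order. If $k$ is odd, $\theta_k$ has trace $1$ and so acts trivially on the middle line. Hence $\cF$ has a basis with $b_i\theta_k=b_{k+1-i}$, unique up to $\diag(t_1,t_2,\ldots,t_2,t_1)$. The group $H_k$ acts simply transitively on all bases with this property. Finally, $T_k$ acts on our basis of $V_k^*$ through the independent characters $t_i$.
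\end{proof}

\paragraph{Principal series}
Let $\alpha_1,\ldots,\alpha_n$ be characters of $F_v^*$ and put $\beta_i=\alpha_i|\cdot|^{(n+1)/2-i}$. Let $I_k$ be the space of smooth functions on $G_k$ with $f(bg)=\alpha(b)f(g)$ for $b\in\overline B_k$, where $\alpha(b)=\prod\alpha_i(b_{ii})$. Let $I_k^\circ$ be the subspace of functions supported in the open $H_k$-orbit. Up to a scalar, the only Whittaker functional on $I_k$ is given by the stable integral $W_f(g)=\int_{N_k}f(\nu g)\psi(\nu)^{-1}d\nu$.

\begin{prop}\label{prop:birch}
For $f\in I_n^\circ$ and $\phi\in\cS(V)$ we have
\[
Z(W_f,\hat\phi,\xi)\doteq\prod_{i\le m}\gamma(s_1,\beta_i\chi,\psi)^{-1}\prod_{\substack{i<j\\ i+j\le n+1}}\gamma(s_2,\beta_i\beta_j\eta,\psi)^{-1}\int_Hf(u_nh)\phi(h^{-1}x_n)\frac{\xi(h)}{|\det_nh|}\,dh .
\]
\end{prop}

The idea of comparing a zeta integral inductively with an integral over the open orbit comes from the work of Li, Liu, Su and Sun \cite{llss} on Rankin--Selberg convolutions. Local Bump--Friedberg integrals are also the subject of the recent preprint \cite{localbf}, with which the proposition may overlap.

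\begin{proof}
Define characters of $H_k$ by $\xi_n=\xi$ and $\xi_k=\xi_{k+1}|\det_k|$. Let $Z_k(f,\Phi)$ be the Bump--Friedberg integral for $G_k$ and $\xi_k$. For $f\in I_k^\circ$ put
\[
\Lambda_k(f,\Phi)=\int_{H_k}f(u_kh)\Phi(y_kh)\xi_k(h)\,dh,\qquad
\Lambda_k^*(f,\phi)=\int_{H_k}f(u_kh)\phi(h^{-1}x_k)\frac{\xi_k(h)}{|\det_kh|}\,dh .
\]
The integrands have compact support modulo $T_k$, and the integrals over $T_k$ are products of Tate integrals. The variable $t_i$ occurs with the character
\[
\kappa_{k,i}=\begin{cases}\alpha_i\alpha_{k+1-i}\,\eta|\cdot|^{s_2+n-k}=\beta_i\beta_{k+1-i}\,\eta|\cdot|^{s_2}&\text{if }2i\le k,\\
\beta_i\chi|\cdot|^{s_1}&\text{if }2i=k+1.\end{cases}
\]
With $\gamma_k=\prod_i\gamma(0,\kappa_{k,i},\psi)$, Tate's functional equation gives
\begin{equation}\label{tate}
\Lambda_k(f,\hat\phi)\doteq\gamma_k^{-1}\Lambda_k^*(f,\phi).
\end{equation}
It therefore suffices to prove
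\begin{equation}\label{induct}
Z_k\doteq(\gamma_1\cdots\gamma_{k-1})^{-1}\Lambda_k\qquad\text{on }I_k^\circ\otimes\cS(V_k^*).
\end{equation}
This is trivial for $k=1$. Assume it for $k$.

The $H_{k+1}$-module $I_{k+1}^\circ$ is compactly induced from a character of $T_{k+1}$. By Frobenius reciprocity and the uniqueness of Tate's functionals, $Z_{k+1}$ is a multiple of $\Lambda_{k+1}$. We find the factor from one test vector.

For $z\in F_v^k$ let $\nu(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)\in G_{k+1}$, and write $z=z^++z^-$ according to the eigenspaces of $\theta_k$. The stabilizer $P$ of $e_{k+1}$ in $H_{k+1}$ consists of the elements $\nu(z^-)h$ with $h\in H_k$, and $dz^-dh$ is a right Haar measure on it. By Lemma \ref{lem:orbit} the $P$-orbit of $\overline B_{k+1}u_k\nu(x_k)$ is open. So this flag together with $e_{k+1}$ lies in the open $H_{k+1}$-orbit. Up to $\doteq$, we may use this pair as the base point in $\Lambda_{k+1}$.

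Let $f$ be supported in that $P$-orbit and of the form $f(g\nu(z))=f'(g)\varphi(z)$ for $g\in G_k$, with $f'\in I_k^\circ$ and $\varphi\in\cS(F_v^k)$. Put $\phi(z^+)=\int\varphi(z^++z^-)\,dz^-$. We can arrange that $\Lambda_k^*(f',\phi)\ne0$. From $\nu(z)h=h\nu(h^{-1}z)$ we get
\[
W_f(h)=|\det h|\,W_{f'}(h)\,\hat\phi(e_kh)\qquad(h\in H_k).
\]
Let $\Phi$ be the characteristic function of $e_{k+1}J$, where $J$ is a sufficiently small compact open subgroup of $H_{k+1}$. Both integrals then reduce to integrals over $P$ against $\xi'=\xi_{k+1}|\det_{k+1}|^{-1}$, multiplied by the same volume $C$. Since $\xi'|\det|=\xi_k$ on $H_k$, we obtain
\begin{align*}
Z_{k+1}(f,\Phi)&\doteq C\int_{(N_k\cap H_k)\backslash H_k}W_f(h)\xi'(h)\,dh=C\,Z_k(f',\hat\phi),\\
\Lambda_{k+1}(f,\Phi)&\doteq C\iint f'(u_kh)\varphi(h^{-1}(x_k+z^-))\xi'(h)\,dz^-dh=C\,\Lambda_k^*(f',\phi).
\end{align*}
Now \eqref{tate} and \eqref{induct} for $k$ give \eqref{induct} for $k+1$.
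\end{proof}

\paragraph{Test vectors}
Assume $v\mid p$. Let $f_0\in I_n$ be supported on $\overline BN(\cO_v)$ and equal to $1$ on $N(\cO_v)$. Let $U_v$ be its stabilizer in $G(\cO_v)$. For $r\ge1$ put
\[
t=\diag(p^{r(n-1)},\ldots,p^r,1),\qquad g_r=u_n^{-1}t,\qquad f_r=\alpha(t)^{-1}\,g_r\cdot f_0 .
\]
Then $f_r$ is supported on $\overline B\,tN(\cO_v)t^{-1}u_n$, and $f_r(u_n)=1$. Let $\phi_r$ be the characteristic function of $x_n+p^rV(\cO_v)$. Let $K_{v,r}$ be the compact open group of all $h\in H(\cO_v)\cap g_rU_vg_r^{-1}$ that fix $\phi_r$.

\begin{lemma}\label{lem:test}
For large $r$ we have $f_r\in I_n^\circ$, and $h\mapsto f_r(u_nh)\phi_r(h^{-1}x_n)$ is the characteristic function of $K_{v,r}$. These groups shrink to $1$ as $r\to\infty$.
\end{lemma}

\begin{proof}
The supports of $f_r$ and $\phi_r$ shrink to $\overline Bu_n$ and $x_n$. By Lemma \ref{lem:orbit} the support of our function shrinks to $1$. The function equals $1$ on $K_{v,r}$, because this group fixes $f_r$ and $\phi_r$.

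Conversely, let $h$ be in the support. Then $h\in H(\cO_v)$, and so $h$ fixes $\phi_r$. Moreover $u_nhu_n^{-1}=b\nu$ with $t^{-1}\nu t\in N(\cO_v)$ and with $b\in\overline B$ close to $1$. The element $t^{-1}bt$ is at least as close to $1$. Hence $g_r^{-1}hg_r\in U_v$.
\end{proof}

\begin{lemma}\label{lem:away}
{\rm(a)} For $v\notin S$, spherical $W\neq0$ and $\Phi=1_{V^*(\cO_v)}$ we have
\[
Z(W,\Phi,\xi)\doteq L(s_1,\pi_v\otimes\chi_v)L(s_2,\Lambda^2\pi_v\otimes\eta_v),
\]
with equality for normalized data if $\psi_v$ is unramified.

\noindent{\rm(b)} For $v\in\Sigma$ there are $\overline\bQ$-valued $W$ and $\Phi$ with $\Phi(0)=0$ such that $Z(W,\Phi,\xi)$ is the same nonzero constant for all $s_1,s_2$ and all $\chi_v,\eta_v$ of conductor dividing $\fm$.
\end{lemma}

\begin{proof}
(a) is the unramified computation of \cite{bf}. A change of $\psi_v$ translates $W$ on the left by a diagonal matrix with last entry $1$.

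(b) Let $P_n$ be the stabilizer of $e_n$ in $G$. By Gelfand and Kazhdan, the restrictions of Whittaker functions to $P_n$ include all smooth $(N,\psi)$-equivariant functions with compact support modulo $N$. Take $W$ whose restriction is supported on $NJ$ and equals $1$ on $J$, for a small compact open subgroup $J$ of $P_n$. Take for $\Phi$ the characteristic function of a small neighbourhood of $e_n$.
\end{proof}

\section{Whittaker cocycles at the real places}\label{sec:real}

In this section $G=\GL_n(\bR)$, $H=H_n(\bR)$, and $\pi$ denotes an archimedean component of our representation, as a smooth representation. Put
\[
J_1=\{1\le k<n\mid k\equiv n\bmod2\},\qquad J_2=\{1\le k<n\mid k\not\equiv n\bmod2\},\qquad q=mm'.
\]
Let $D_k$ be the discrete series of $\GL_2(\bR)$ of weight $k+1$, trivial on $\bR_{>0}$. By \cite[\S3.5]{clozel}, $\pi$ is the irreducible tempered representation induced from $\bigotimes_{k\in J_2}D_k$, with an additional factor $1$ or $\sgn$ if $n$ is odd.

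Call $\delta\in\{0,1\}$ \emph{admissible} if $n$ is even or if $-1$ acts on $\pi$ by $(-1)^\delta$. Let $\fp$ be the quotient of $\mathfrak{gl}_n$ by the Lie algebra of $K=\bR_{>0}O(n)$. For admissible $\delta$ the space
\[
H^q(\mathfrak{gl}_n,K;\pi\otimes\sgn^\delta)=\Hom_K(\Lambda^q\fp,\pi\otimes\sgn^\delta)
\]
is one-dimensional (loc.\ cit.). Fix a generator $\omega$.

On the symmetric $m\times m$ matrices we define an $m$-form with values in $\cS(V^*)$ by
\begin{equation}\label{gauss}
\varphi(Y_1,\ldots,Y_m)(y)=\det(yY_1,\ldots,yY_m)\,e^{-\pi\,y\,y^t}.
\end{equation}
We view it as a form on the tangent space of $H/SO(m)\times SO(m')$, through the factor of $H$ that acts on $V$. This space has dimension $q+m$. Evaluating $\omega\wedge\varphi$ on a basis therefore gives an element of $\pi\otimes\cS(V^*)$. We identify $\pi$ with its Whittaker model and write $Z(\omega\wedge\varphi,\xi)$ for the zeta integral of this element.

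\begin{theorem}\label{thm:arch}
If
\begin{equation}\label{signs}
\chi(-1)=(-1)^{m'+1+\delta}\qquad\text{and}\qquad\eta(-1)=(-1)^{n+1},
\end{equation}
then $Z(\omega\wedge\varphi,\xi)$ is holomorphic and nonzero at $(s_1,s_2)=(s_0,1)$. Otherwise it vanishes identically.
\end{theorem}

The analogous statement for Rankin--Selberg integrals is a theorem of Sun \cite{sun}, proved by a different method. For explicit archimedean Bump--Friedberg integrals when $n=4$, see \cite{him}.

\paragraph{Asymptotic expansions}
Let $A$ be the group of positive diagonal matrices modulo scalars, with coordinates $y_i=a_i/a_{i+1}$. Let $M$ be the group of diagonal matrices with entries $\pm1$. We write characters of $A$ as $y^\mu$ and compare real exponents coordinatewise. Put $\rho_i=i(n-i)/2$. Let $E_{ab}$ be the matrix units in $\fn=\mathrm{Lie}(N)_\bC$, and $E_i=E_{i,i+1}$. A wedge product of matrix units has weight $\mu$, where $\mu_i$ is the number of its factors with $a\le i<b$.

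We use two standard facts (\cite[\S4]{js2}, \cite[\S15.2]{wallach}). First, for $W\in\pi$ the function $W|_A$ is a finite sum of terms $y^\lambda(\log y)^l\phi(y)$ with $\phi\in\cS(\bR^{n-1})$. Hence it has an asymptotic expansion
\[
W(y)\sim\sum_\mu P_\mu(W)\,y^\mu,\qquad P_\mu(W)\in\bC[\log y_1,\ldots,\log y_{n-1}],
\]
and the $P_\mu(W)$ have bounded degree and depend continuously on $W$. Second, as $\pi$ is tempered, we have for all $\varepsilon,B>0$
\begin{equation}\label{tempered}
|W(y)|\ll\prod_iy_i^{\rho_i-\varepsilon}(1+y_i)^{-B}.
\end{equation}
We call an element of $\Lambda^\bullet\fn$ \emph{small at $i$} if all its weights satisfy $\mu_i<\rho_i$.

The cocycle $\omega$ defines a closed $q$-form $\tilde\omega$ on $G/K\cong N\times A$ with $\nu^*\tilde\omega=\psi(\nu)\tilde\omega$ for $\nu\in N$. For $c\in\Lambda^\bullet\fn$ we contract $\tilde\omega$ with the vector fields of the left action of $N$ given by $c$, and restrict the result to $A$. Call this form $\tilde\omega(c)$. If $c$ has weight $\mu$, its coefficients in the basis formed from the $d\log y_i$ are of the shape $y^{-\mu}W(y)$.

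Cartan's formula gives
\begin{equation}\label{cartan}
d\,\tilde\omega(c)=\tilde\omega(\partial c).
\end{equation}
Here $\partial$ is the twisted Chevalley--Eilenberg differential, determined by $\partial1=0$ and
\[
\partial(E\wedge c)+E\wedge\partial c=(d\psi(E)-\ad E)\,c\qquad(E\in\fn).
\]
Since $d\psi(E_i)\ne0$, the operators
\[
\sigma_i=E_i\wedge(d\psi(E_i)-\ad E_i)^{-1}=\sum_{t\ge0}d\psi(E_i)^{-t-1}E_i\wedge(\ad E_i)^t
\]
satisfy $\partial\sigma_i+\sigma_i\partial=1$. The operator $\sigma_i$ changes only the $i$-th coordinate of a weight, and $\sigma_i\sigma_j=-\sigma_j\sigma_i$ for $|i-j|\ge2$. For a set $J$ of pairwise nonadjacent indices we put $\sigma_J=\prod_{j\in J}\sigma_j$.

Three elements of $\Lambda^\bullet\fn$ will be important:
\[
c_0=\bigwedge_{\substack{a<b<n\\ a\equiv b}}E_{ab},\qquad c_1=\bigwedge_{\substack{a<b\\ b\not\equiv n}}E_{ab},\qquad c_2=\bigwedge_{\substack{a<b\\ b\equiv n}}E_{ab},
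\]
where congruences are modulo $2$. Counting factors gives the $k$-th coordinates of their weights:
\begin{equation}\label{weights}
\begin{array}{c|ccc}
&c_0&c_1&c_2\\\hline
k\in J_1&\rho_k-\lceil k/2\rceil&\rho_k&\rho_k\\
k\in J_2&\rho_k-k/2&\rho_k-k/2&\rho_k+k/2
\end{array}
\end{equation}
We denote the weight of $c_2$ by $\mu^*$. The degree of $c_2$ is $q$, and that of $c_0$ is $q-(n-1)$.

Each $c_j$ is the top exterior power of a nilpotent subalgebra. So $\partial c_j$ is a linear combination of the elements obtained by deleting one simple root vector $E_i$. In particular $\partial c_0=0$, and $\partial c_1$ is a sum of elements each of which is small at some $i\in J_1$.

\paragraph{Reduction to one coefficient}

\begin{lemma}\label{lem:chains}
{\rm(a)} Modulo elements that are small at some $i\in J_1$, the element $\sigma_{J_1}c_0$ is a nonzero multiple of $c_1$.

\noindent{\rm(b)} Modulo elements of weights $\mu\le\mu^*$ with $\mu\ne\mu^*$, the element $\sigma_{J_2}c_1$ is a nonzero multiple of $c_2$.
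\end{lemma}

\begin{proof}
(a) Up to nonzero factors, the elements $\prod_{k\in J_1}(\ad E_k)^{t_k}c_0$ are the coefficients of the monomials $\prod x_k^{t_k}$ in $\Ad(g)c_0$, where $g=\exp\sum_{k\in J_1}x_kE_k$.

Now $c_0$ is the product of the factors $E_{kl}\wedge E_{k+1,l+1}$ for $k<l$ in $J_1$ and, if $n$ is even, of the factors $E_{1,l+1}$ for $l\in J_1$. The latter are fixed by $g$. The former are mapped to
\[
E_{kl}\wedge E_{k+1,l+1}+x_k\,E_{kl}\wedge E_{k,l+1}-x_l\,E_{k,l+1}\wedge E_{k+1,l+1}.
\]
By \eqref{weights}, the contribution of a monomial to $\sigma_{J_1}c_0$ is small at $l$ unless $t_l\ge\lceil l/2\rceil-1$. This bound is the number of $k\in J_1$ with $k<l$. Each pair $k<l$ contributes at most one of $x_k,x_l$. Starting with the largest $l$, we see that all the inequalities hold only if every pair contributes $x_l$. The corresponding coefficient, multiplied by $\bigwedge_{l\in J_1}E_l$, is $\pm c_1$.

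(b) For $g=\exp\sum_{k\in J_2}x_kE_k$ we have
\[
\Ad(g)c_1=\pm\bigwedge_{k\in J_2}\bigwedge_{a<k}(E_{ak}-x_kE_{a,k+1}).
\]
The coefficient of $\prod x_k^{k-1}$, multiplied by $\bigwedge_{k\in J_2}E_k$, is $\pm c_2$. All other monomials that occur divide this one.
\end{proof}

\begin{lemma}\label{lem:exponents}
We have $P_\mu=0$ for all $\mu\in\bZ^{n-1}$ with $\mu\le\mu^*$ and $\mu\ne\mu^*$.
\end{lemma}

\begin{proof}
By \eqref{tempered}, $P_\mu\ne0$ implies $\mu\ge\rho$. Let $\mu\le\mu^*$ be minimal with $P_\mu\neq0$. On $A$ the element $E_i$ multiplies $W$ by $d\psi(E_i)y_i$, and the other $E_{ab}$ act by zero. Hence $P_\mu$ kills $\fn\pi$. The coefficient of a monomial of maximal degree in the image of $P_\mu$ is then an $N$-invariant functional on which $A$ acts by $y^\mu$.

By Frobenius reciprocity $\pi$ embeds in a principal series with parameter $\mu-\rho$. Comparing infinitesimal characters, we find that the $\mu_k-\rho_k$ are the partial sums of a permutation of $(\frac{n-1}2,\ldots,\frac{1-n}2)$. These sums vanish for $k\in J_1$. So for $k\in J_2$ the entries in positions $k,k+1$ are $z_k,-z_k$, where $z_k=\mu_k-\rho_k\in[0,k/2]$. The $z_k$ must be a permutation of the positive entries, which are the numbers $k/2$ with $k\in J_2$. This forces $z_k=k/2$ for all $k$, i.e.\ $\mu=\mu^*$.
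\end{proof}

\begin{prop}\label{prop:stokes}
The polynomial $P_{\mu^*}(\omega(c_2))$ is constant, and $\int_A\tilde\omega(c_0)$ is a nonzero multiple of it.
\end{prop}

\begin{proof}
We have $\tilde\omega(c_2)=\pm y^{-\mu^*}\omega(c_2)(y)$. All weights of $\partial c_2$ lie strictly below $\mu^*$. Comparing the coefficients of $y^0$ in \eqref{cartan} and using Lemma \ref{lem:exponents}, we get $dP_{\mu^*}(\omega(c_2))=0$.

Let $f$ be a finite sum of terms $y^\lambda(\log y)^l\phi(y)$. Let $\mathrm{CT}_if$ be the coefficient of $y_i^0(\log y_i)^0$ in its expansion at $y_i=0$. Let $\mathrm{FP}_if$ be the same coefficient of $\int_{y_i}^\infty f\,d\log y_i$. Both are functions of the same type in the remaining variables. Operators belonging to different variables commute, and $\mathrm{FP}_i(y_i\,\partial f/\partial y_i)=-\mathrm{CT}_if$.

For $I\subseteq\{1,\ldots,n-1\}$, apply $\prod_{i\in I}\mathrm{CT}_i\prod_{i\notin I}\mathrm{FP}_i$ to the coefficient of $\bigwedge_{i\notin I}d\log y_i$ in $\tilde\omega(c)$, and call the result $[c,I]$. By \eqref{cartan} and \eqref{tempered} we have
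\begin{equation}\label{stokes}
[\partial c,I]=\sum_{j\notin I}\pm[c,I\cup\{j\}],\qquad[c,I]=0\ \text{ if $c$ is small at some $i\in I$.}
\end{equation}

Let $J$ be a set of pairwise nonadjacent indices, disjoint from $I$. Suppose that $c$ is small at every $i\notin I$, and that $\partial c$ is a sum of elements each small at some $i\in I$. We claim that
\begin{equation}\label{move}
[c,I]=\pm[\sigma_Jc,I\cup J].
\end{equation}
Let $J'\subseteq J$ and $j\in J\setminus J'$, and apply \eqref{stokes} to $\sigma_j\sigma_{J'}c$ and $I\cup J'$. We have
\[
\partial(\sigma_j\sigma_{J'}c)=\sigma_{J'}c+\sum_{i\in J'}\pm\sigma_j\sigma_{J'\setminus\{i\}}c\pm\sigma_j\sigma_{J'}\partial c .
\]
The $i$-th term of the sum is small at $i\in J'$, and the last term is a sum of elements small at indices in $I$. So only $\sigma_{J'}c$ contributes to the left side of \eqref{stokes}. Only the index $j$ contributes to the right side, because $\sigma_j\sigma_{J'}c$ is small at every index outside $I\cup J'\cup\{j\}$. Now \eqref{move} follows by induction on $J'$.

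By \eqref{weights} the integral of $\tilde\omega(c_0)$ converges absolutely, so it equals $[c_0,\emptyset]$. By \eqref{move} and Lemma \ref{lem:chains}(a) this is a nonzero multiple of $[c_1,J_1]$. By \eqref{move} again and by Lemmas \ref{lem:chains}(b) and \ref{lem:exponents}, the latter is a nonzero multiple of $[c_2,J_1\cup J_2]=\pm P_{\mu^*}(\omega(c_2))$.
\end{proof}

\paragraph{Nonvanishing of the coefficient}

\begin{prop}\label{prop:leading}
We have $P_{\mu^*}(\omega(c_2))\ne0$.
\end{prop}

\begin{proof}
Let $\epsilon=(\epsilon_1,\ldots,\epsilon_n)$ be $\det^\delta$ times the character of $M$ on $c_2$. Then $\omega(c_2)$ lies in the $\epsilon$-eigenspace of $\pi$. Counting factors gives $\epsilon_k\epsilon_{k+1}=\sgn^{k+1}$ for $k\in J_2$.

Let $\tau$ be the character $\epsilon\cdot y^{\mu^*-\rho}$ of the diagonal torus. On the block $\{k,k+1\}$ with $k\in J_2$ it equals $(\epsilon_k|\cdot|^{k/2},\epsilon_{k+1}|\cdot|^{-k/2})$. Its normalized induction $\mathcal I_k$ from the upper Borel subgroup of $\GL_2(\bR)$ sits in an exact sequence
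\[
0\to D_k\to\mathcal I_k\to L_k\to0
\]
with $L_k$ irreducible of dimension $k$. The induction from the lower Borel subgroup has $D_k$ as a quotient.

Let $\mathcal I$ and $\overline{\mathcal I}$ be the normalized inductions of $\tau$ from the upper and lower Borel subgroups of $G$. By induction in stages, $\pi$ is a subrepresentation of $\mathcal I$ and a quotient of $\overline{\mathcal I}$. For odd $n$ the sign character on the remaining block is the right one, because $\epsilon(-1)=(-1)^\delta$.

A principal series has a unique Whittaker functional up to scalars. On functions $f$ with compact support in the open cell it is given by the Jacquet integral \cite{chm}. For such $f\in\overline{\mathcal I}$ and $z\in M$, the Whittaker function is therefore
\[
W_f(zy)=\epsilon(z)\,y^{\mu^*}\int_Nf(\nu)\,\psi\big(zy\,\nu\,(zy)^{-1}\big)^{-1}d\nu .
\]
Letting $y\to0$, we see that the composite $P^\epsilon$ of $P_{\mu^*}$ with the projection to the $\epsilon$-eigenspace is nonzero. It kills $\fn\pi$ by Lemma \ref{lem:exponents}. Let $\ell$ be the coefficient of a monomial of maximal degree in its image. It suffices to show that $\ell(\omega(c_2))\ne0$.

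By Frobenius reciprocity, $\ell$ is evaluation at $1$ composed with an embedding $\pi\to\mathcal I$. The generic representation $\pi$ occurs only once in $\mathcal I$, so up to a scalar this is the embedding above. By Shapiro's lemma and Kostant's theorem (\cite[III.3]{bw}),
\[
H^\bullet(\mathfrak{gl}_n,K;\mathcal I\otimes\sgn^\delta)\cong\Lambda^\bullet\fa^*\otimes(\bC c_2)^*,\qquad\fa=\mathrm{Lie}(A).
\]
Here we use that $c_2$ spans the weight space of $\Lambda^\bullet\fn$ for the extremal weight $\mu^*$. Thus the lowest degree is $q$, and the image of the class of $\omega$ is given by the number $\ell(\omega(c_2))$.

It remains to see that $\pi\to\mathcal I$ is surjective on cohomology in this degree. We compute both cohomologies by \cite[III.3.3]{bw} for the parabolic subgroup with blocks $\{k,k+1\}$, $k\in J_2$. This computation is functorial in the inducing representation. By the K\"unneth formula, and up to taking invariants under a finite group, the map in the lowest degree is the tensor product of the maps
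\[
H^1(\mathfrak{sl}_2,SO(2);D_k\otimes L_k)\to H^1(\mathfrak{sl}_2,SO(2);\mathcal I_k\otimes L_k).
\]
These are surjective since $H^1(\mathfrak{sl}_2,SO(2);L_k\otimes L_k)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arch}]
Let $(z,z')\in O(m)\times O(m')$. It acts on the top exterior power of the tangent space by $\det(z)^{m+1}\det(z')^{m'+1}$. The forms $\omega$ and $\varphi$ are equivariant up to the factors $\det(z)^\delta\det(z')^\delta$ and $\det(z)$ respectively. So the four components of $H$ contribute equally if
\[
\xi(z,z')=\det(z)^{m+\delta}\det(z')^{m'+1+\delta},
\]
and they cancel otherwise. This condition is \eqref{signs}.

Let $\mu$ be the weight of $c_0$. At $(s_0,1)$, the quotient of $\xi(a)$ by the modulus character of the upper Borel subgroup of $H$ is $a_n^my^{-\mu}$ for positive diagonal $a$. By \eqref{tempered} and \eqref{weights} the integral converges absolutely near this point.

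At that point, the contribution of the identity component is the integral of $\tilde\omega\wedge\varphi_{e_n}$ modulo $N\cap H$. Here $\varphi_y$ is the differential form on the symmetric space defined by $\varphi(\cdot)(yh)\det_nh$. Differentiating $w=y\,hh^t$ shows that, up to a constant,
\begin{equation}\label{pullback}
\varphi_y\ \text{ is the pull-back of }\ e^{-\pi\,w\,y^t}\,dw_1\wedge\cdots\wedge dw_m\ \text{ under }\ h\mapsto w=y\,hh^t .
\end{equation}
Take $y=e_n$ and $h=\nu a$ with $\nu\in N\cap H$. Then $w=a_n^2(x_1,\ldots,x_{m-1},1)$, where the $x_i$ are the free entries in the last column of $\nu$. Hence $\varphi_{e_n}$ is a nonzero multiple of
\[
a_n^{2m}e^{-\pi a_n^2}\,d\log a_n\wedge dx_1\wedge\cdots\wedge dx_{m-1}.
\]
The remaining directions of $N\cap H$ are the factors of $c_0$. So the integral is a nonzero multiple of $\int_A\tilde\omega(c_0)$, and we conclude by Propositions \ref{prop:stokes} and \ref{prop:leading}.
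\end{proof}

\section{Eisenstein classes}\label{sec:eis}

\paragraph{The classes of a lattice}
Let $L$ be a lattice in an oriented real vector space of dimension $l\ge2$, with volume form $dw$ and dual lattice $L^*$. Let $X$ be the cone of positive definite forms $Q$ on the dual space. For $y$ in the dual space let $\varphi_y$ be the closed $l$-form on $X$ obtained by pulling back $e^{-\pi\langle y,w\rangle}dw$ under $Q\mapsto w=Q(y,\cdot)$.

Let $\Gamma\subseteq\mathrm{SL}(L)$ be a subgroup. Let $a$ be a $\Gamma$-invariant $R$-valued function on $L_\bQ/L$ with sum zero, supported on finitely many points of order prime to $p$. Let $t\ne0$ be a $\Gamma$-fixed point of $p$-power order. Put $\phi(x)=a(x-t)$ and
\begin{equation}\label{theta}
\cE(\phi)=\int_{\bR_{>0}}\ \sum_{y\in L^*}\hat\phi(y)\,\varphi_y,\qquad\hat\phi(y)=\frac1{\mathrm{covol}(L)}\sum_x\phi(x)e^{2\pi i\langle y,x\rangle}.
\end{equation}
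The integral is taken along the fibres of $X\to X/\bR_{>0}$. It converges at both ends, by Poisson summation and because $\phi(0)=0$.

The fibre integral of a single form $\varphi_y$, $y\neq0$, is a constant multiple of $Q(y,y)^{-l}$ times the pull-back of $\sum_i(-1)^iw_i\,dw_1\cdots\widehat{dw_i}\cdots dw_l$. Inserting a power of the fibre coordinate, we see that $\cE(\phi)$ is Nori's Eisenstein series: the sum of these forms, weighted by $\hat\phi(y)Q(y,y)^{-s}$ and continued analytically to $s=0$. We use the following result.

\begin{theorem}[\cite{nori}; {\cite[\S\S3--4]{bkl}}]\label{thm:bkl}
There is a constant $c_l\ne0$, depending only on $l$, such that the closed form $c_l\,\cE(\phi)$ represents the image of a class in $H^{l-1}(\Gamma,R)$.
\end{theorem}

The class in question is the image under the augmentation of the Eisenstein class of \cite[Def.\ 3.32]{bkl}. By \cite[\S4]{gs} it is a specialization of the adelic class. For the description by theta series see also \cite{bcg}.

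\paragraph{Restriction to $H$}
For a neat compact open subgroup $K=K^pK_p$ of $H(\bA_f)$ put
\[
Y_K=H(F)\backslash H(\bA)\big/\,\bR_{>0}\cdot(SO(m)\times SO(m'))^d\cdot K,
\]
with $\bR_{>0}$ embedded diagonally in the centre of $G(F_\infty)$. This is an oriented manifold of dimension $dq+dm-1$.

Let $\phi=\phi^p\otimes\phi_p\in\cS(V(\bA_f))$. Assume that $\phi^p$ is $R$-valued and $K^p$-invariant with integral zero. Assume that $\phi_p$ is the characteristic function of a $K_p$-stable coset of a lattice, and that this coset does not contain $0$. Let $\varphi_\infty$ be the product of the forms \eqref{gauss} over $v\mid\infty$. The theta series
\begin{equation}\label{adelictheta}
|{\det}_nh|\sum_{y\in V^*(F)}\hat\phi(yh_f)\,\varphi_\infty(\cdot)(yh_\infty)
\end{equation}
defines a form of degree $dm$. Integrating it over $\bR_{>0}$ we obtain a form $\cE(\phi)$ on $Y_K$, of degree $dm-1$ and of moderate growth.

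\begin{coro}\label{cor:eis}
There is a constant $c\ne0$, independent of $\phi$ and $K$, such that $c\,\cE(\phi)$ is closed and its class comes from $H^{dm-1}(Y_K,R)$.
\end{coro}

\begin{proof}
The component of $Y_K$ through $h_f$ is a quotient by an arithmetic group $\Gamma\subseteq H(F)\cap H(F_\infty)^0$. Choose a $K^p$-stable lattice of periods of $\phi^p$. Together with the lattice at $p$, and after translation by $h_f$, it defines a $\Gamma$-stable lattice $L\subseteq V(F)$ of rank $dm$. On $L_\bQ/L$ the function $x\mapsto\phi(h_f^{-1}x)$ has the form $a(x-t)$ considered above. By \eqref{pullback}, our form is a fixed multiple of the pull-back of \eqref{theta}.
\end{proof}

\section{Integrality of Stickelberger elements}\label{sec:global}

We return to the global representation $\pi$ and choose an admissible $\delta_v$ for each $v\mid\infty$.

\begin{theorem}\label{thm:twovar}
Let $\pi$ be ordinary of weight zero. There are $\Omega_0\in\bC^*$ and an $R$-valued measure $\mu$ on $\cG\times\cG$ with the following property. Let $\chi,\eta$ be characters of $\cG$ of finite order. If \eqref{signs} holds at every $v\mid\infty$, then $L^*(s,\pi\otimes\chi)$ is holomorphic at $s_0$, $L^*(s,\Lambda^2\pi\otimes\eta)$ is holomorphic at $1$, and
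\[
\int_{\cG\times\cG}\chi\otimes\eta\;d\mu=\Omega_0^{-1}\,L^*(s_0,\pi\otimes\chi)\,L^*(1,\Lambda^2\pi\otimes\eta).
\]
Otherwise the integral is zero.
\end{theorem}

\begin{proof}
The proof has three steps.

\emph{The cuspidal class.} For $v\nmid p\infty$ choose $W_v$ and $\Phi_v=\hat\phi_v$ as in Lemma \ref{lem:away}, with algebraic values. Since $\Sigma\ne\emptyset$, the function $\phi^p=\bigotimes\phi_v$ has integral zero. After scaling, it is $R$-valued. For $v\mid p$ the Whittaker functional of $I_n$ factors through $\pi_v$, by uniqueness. We take $W_v=W_{f_0}$, which also has algebraic values.

Fix a neat compact open subgroup $U^p\subseteq G(\bA_f^p)$ fixing $\bigotimes_{v\nmid p\infty}W_v$, and put $U=U^p\prod_{v\mid p}U_v$. The $W_v$ and the cocycles $\omega$ at the real places determine a closed cuspidal form $\omega_\pi$ of degree $dq$ on
\[
Y^G=G(F)\backslash G(\bA)/\bR_{>0}\cdot SO(n)^d\cdot U .
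\]
It is rapidly decreasing, and so defines a class in $H_c^{dq}(Y^G,\bC)$ by \cite{borel}. The $\overline\bQ$-structures on $\pi_f$ given by cohomology and by the Whittaker model agree up to a scalar \cite{clozel,rs}. After multiplying $\omega_\pi$ by a nonzero constant, we may therefore assume that its class comes from $H_c^{dq}(Y^G,R)$.

\emph{The cup product.} Fix an open subgroup $K^p\subseteq U^p\cap H(\bA_f^p)$ that fixes $\phi^p$ and lies in the kernel of
\[
\mathrm{rec}_H:H(\bA)\to\cG\times\cG,\qquad h\mapsto\big(\mathrm{rec}({\det}_1h/{\det}_0h),\ \mathrm{rec}({\det}_0h)\big).
\]
For large $r$ put $K_r=K^p\prod_{v\mid p}K_{v,r}$. Let $\cG_r$ be the finite quotient of $\cG\times\cG$ by $\mathrm{rec}_H(K_r)$. By Lemma \ref{lem:test} these quotients are cofinal.

We write $g_r$, $\phi_r$ and $\alpha(t)$ for the products over $v\mid p$ of the local objects. Since $g_r^{-1}K_rg_r\subseteq U$, the map $h\mapsto hg_r$ induces a proper map $\iota_r:Y_{K_r}\to Y^G$. Twisted embeddings of this kind are studied systematically in \cite{loeffler}. The map $\mathrm{rec}_H$ divides $Y_{K_r}$ into open and closed subsets $Y_\sigma$, indexed by $\sigma\in\cG_r$. Put
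\[
\Theta_r=\alpha(t)^{-1}\sum_{\sigma\in\cG_r}\Big(\int_{Y_\sigma}\iota_r^*\omega_\pi\wedge c\,\cE(\phi^p\otimes\phi_r)\Big)[\sigma].
\]
The first form is rapidly decreasing and the second has moderate growth. By \cite{borel} each integral is thus the value of a cup product on the fundamental class. Both classes are $R$-integral, by the first step and Corollary \ref{cor:eis}. Moreover $\alpha(t)\in R^*$, because $\pi$ is ordinary. Hence
\[
\Theta_r\in R[\cG_r].
\]

\emph{Evaluation.} Let $\chi\otimes\eta$ be a character of $\cG_r$. For a cusp form $f$ in $\pi$ and $\Phi\in\cS(V^*(\bA))$ consider
\[
\mathcal Z(f,\Phi,\xi)=\int_{H(F)\backslash H(\bA)}f(h)\sum_{0\ne y\in V^*(F)}\Phi(yh)\,\xi(h)\,dh .
\]
If $\Phi$ and its Fourier transform vanish at $0$, this is an entire function of $(s_1,s_2)$, by Poisson summation. For factorizable data it equals $\prod_vZ(W_v,\Phi_v,\xi_v)$ in a nonempty open set of absolute convergence (\cite{bf}; see also \cite{matringe2}).

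Insert \eqref{adelictheta} into the definition of $\Theta_r$. We find that, up to a nonzero constant independent of $r,\chi,\eta$, the number $\vol(K_r)\cdot(\chi\otimes\eta)(\Theta_r)$ is the value of $\mathcal Z$ at $(s_0,1)$ for the following data:
\[
\omega\wedge\varphi\ \text{ at }v\mid\infty,\qquad(W_{f_r},\hat\phi_r)\ \text{ at }v\mid p,\qquad(W_v,\Phi_v)\ \text{ elsewhere.}
\]
The two vanishing conditions hold because of the places in $\Sigma$ and the places above $p$, respectively.

By Lemma \ref{lem:test}, the integral over $H$ in Proposition \ref{prop:birch} equals $\vol(K_{v,r})$. Together with Lemma \ref{lem:away} this gives an identity of meromorphic functions
\[
\frac{\mathcal Z}{\vol(K_r)}=C\,\xi(h_0)\prod_{v\mid\infty}Z(\omega\wedge\varphi,\xi_v)\cdot L^*(s_1,\pi\otimes\chi)\,L^*(s_2,\Lambda^2\pi\otimes\eta).
\]
Here $C\ne0$ and $h_0\in H(\bA_f)$ do not depend on $r,\chi,\eta$.

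If \eqref{signs} fails at some real place, the right side vanishes. Otherwise, by Theorem \ref{thm:arch}, the archimedean factor is holomorphic and nonzero at $(s_0,1)$, and its value there is the same for all such $\chi,\eta$. The product of the two $L$-functions is then holomorphic at this point. So is each of them, since they are nonzero functions of separate variables.

Let $\sigma_0=\mathrm{rec}_H(h_0)$. We have shown that, for a suitable $\Omega_0$, the elements $[\sigma_0]^{-1}\Theta_r\in R[\cG_r]$ take the asserted values on all characters of $\cG_r$. These values do not depend on $r$. So the elements are compatible under the projections, and they define $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first find $\chi$ with $L^*(s_0,\pi\otimes\chi)\ne0$. For $i\le m$ we have
\[
\beta_{v,i}\chi_v|\cdot|^{s_0}=\alpha_{v,i}\chi_v|\cdot|^{m+1-i}.
\]
As $\alpha_{v,i}\chi_v$ is unit valued, this character is never trivial. It equals $|\cdot|$ only if $i=m$ and $\alpha_{v,m}\chi_v=1$. So the gamma factors in $L^*(s,\pi\otimes\chi)$ are finite and nonzero at $s_0$ as soon as $\alpha_{v,m}\chi_v\ne1$ for all $v\mid p$.

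If $n$ is even, we take $\chi$ from (NV) and choose the $\delta_v$ so that the first condition in \eqref{signs} holds.

If $n$ is odd, let $\chi'$ be a Dirichlet character of $p$-power conductor with $\chi'(-1)=(-1)^m$. Let $\chi$ be the product of $\chi'\circ N_{F/\bQ}$ and the central character of $\pi$. Then the first condition in \eqref{signs} holds for the admissible $\delta_v$. If the conductor of $\chi'$ is large, we also have $\alpha_{v,m}\chi_v\ne1$ for all $v\mid p$. Finally $L^S(1,\pi\otimes\chi)\ne0$ by \cite{js1}.

The assertion for $\fm$ follows from the assertion for any multiple of $\fm$ supported on $\Sigma$. We may therefore assume that $\chi$ is a character of $\cG$. Let $\mu_\pi$ be the image of $(\chi\otimes1)\cdot\mu$ under the second projection $\cG\times\cG\to\cG$. It is $R$-valued. Put
\[
\Omega=\Omega_0/L^*(s_0,\pi\otimes\chi).
\]
By Theorem \ref{thm:twovar}, the image of $\mu_\pi$ in $R[\Gal(K/F)]$ is $\Omega^{-1}\Theta(\pi,K/F)$.
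\end{proof}

\begin{thebibliography}{99}
\bibitem{ag} A. Ash, D. Ginzburg, \emph{$p$-adic $L$-functions for $\GL(2n)$}, Invent. Math. 116 (1994).
\bibitem{bkl} A. Beilinson, G. Kings, A. Levin, \emph{Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields}, Math. Ann. 371 (2018).
\bibitem{bcg} N. Bergeron, P. Charollois, L. Garc\'{\i}a, \emph{Transgressions of the Euler class and Eisenstein cohomology of $\GL_N(\bZ)$}, Jpn. J. Math. 15 (2020).
\bibitem{borel} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. 14, 1981.
\bibitem{bw} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem{bf} D. Bump, S. Friedberg, \emph{The exterior square automorphic $L$-functions on $\GL(n)$}, Israel Math. Conf. Proc. 3 (1990).
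\bibitem{chm} W. Casselman, H. Hecht, D. Mili\v{c}i\'c, \emph{Bruhat filtrations and Whittaker vectors for real groups}, Proc. Sympos. Pure Math. 68 (2000).
\bibitem{clozel} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem{cpr} J. Coates, B. Perrin-Riou, \emph{On $p$-adic $L$-functions attached to motives over $\bQ$}, Adv. Stud. Pure Math. 17 (1989).
\bibitem{djr} M. Dimitrov, F. Januszewski, A. Raghuram, \emph{$L$-functions of $\GL_{2n}$: $p$-adic properties and non-vanishing of twists}, Compos. Math. 156 (2020).
\bibitem{gs} A. Galanakis, M. Spie{\ss}, \emph{Adelic Eisenstein classes and divisibility properties of Stickelberger elements}, arXiv preprint, February 2024.
\bibitem{grobner} H. Grobner, \emph{A rationality result for the exterior and the symmetric square $L$-function}, arXiv:1412.8082.
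\bibitem{him} M. Hirano, T. Ishii, T. Miyazaki, \emph{Whittaker functions on $\GL(4,\bR)$ and archimedean Bump--Friedberg integrals}, arXiv:2409.00401.
\bibitem{js1} H. Jacquet, J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).
\bibitem{js2} H. Jacquet, J. Shalika, \emph{Exterior square $L$-functions}, in: Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.
\bibitem{llss} J.-S. Li, D. Liu, F. Su, B. Sun, \emph{Rankin--Selberg convolutions for $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ for principal series representations}, Sci. China Math. 66 (2023).
\bibitem{loeffler} D. Loeffler, \emph{Spherical varieties and norm relations in Iwasawa theory}, J. Th\'eor. Nombres Bordeaux 33 (2021).
\bibitem{lw} D. Loeffler, C. Williams, \emph{$p$-adic $L$-functions for $\GL(3)$}, arXiv:2111.04535.
\bibitem{mahnkopf} J. Mahnkopf, \emph{Eisenstein cohomology and the construction of $p$-adic analytic $L$-functions}, Compos. Math. 124 (2000).
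\bibitem{matringe1} N. Matringe, \emph{On the local Bump--Friedberg $L$-function}, J. Reine Angew. Math. 709 (2015).
\bibitem{matringe2} N. Matringe, \emph{A specialisation of the Bump--Friedberg $L$-function}, Canad. Math. Bull. 58 (2015).
\bibitem{nori} M. Nori, \emph{Some Eisenstein cohomology classes for the integral unimodular group}, Proc. ICM Z\"urich 1994, Birkh\"auser, 1995.
\bibitem{ry} M. Radziwi{\l}{\l}, L. Yang, \emph{Non-vanishing of twists of $\GL_4(\bA_\bQ)$ $L$-functions}, arXiv:2304.09171.
\bibitem{rs} A. Raghuram, F. Shahidi, \emph{On certain period relations for cusp forms on $\GL_n$}, Int. Math. Res. Not. (2008).
\bibitem{shahidi} F. Shahidi, \emph{On non-vanishing of twisted symmetric and exterior square $L$-functions for $\GL(n)$}, Pacific J. Math. 181 (1997).
\bibitem{sun} B. Sun, \emph{The nonvanishing hypothesis at infinity for Rankin--Selberg convolutions}, J. Amer. Math. Soc. 30 (2017).
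\bibitem{wallach} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem{localbf} \emph{On local Bump--Friedberg integrals}, arXiv:2612.07014.
\bibitem{ek} \emph{Eisenstein--Kronecker classes and $p$-adic Rankin--Selberg $L$-functions}, arXiv:2612.50575.
\end{thebibliography}

\end{document}
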